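\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\calclayout

\begin{document}
\title[Blow-up in modulation spaces]{On blow-up in modulation spaces for the defocusing nonlinear Schr\"odinger equation with non-decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing Schr\"odinger equation in the plane with nonlinearity $|u|^{2m}u$, $m\geq 10$ an integer, is not globally well-posed in the modulation space $M_{\infty,1}$, although it is energy-subcritical and locally well-posed in this space. We construct arbitrarily small, smooth, almost periodic initial data with absolutely convergent Fourier series whose solutions become unbounded at the origin in finite time. The construction decomposes the solution into unit frequency cubes and drives the associated square function to infinity by repeated four-wave amplification and refocusing.
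\end{abstract}
\maketitle

\section{Introduction}
This article concerns global existence for the defocusing nonlinear Schr\"odinger equation with initial data that do not decay:
\begin{equation}
\label{eq:NLS}
\left\{\begin{array}{cl}
i\partial_t u+\Delta u&=|u|^{2m}u,\quad (t,x)\in\R\times\R^d,\quad m\in\N,\\
u(0)&=u_0\in M_{\infty,1}(\R^d).
\end{array}\right.
\end{equation}
Let $(\Box_k)_{k\in\Z^d}$ be the Fourier multipliers given by the integer translates of a non-negative bump function that sum to one. The modulation spaces are normed by
\begin{equation*}
\|f\|_{M^s_{p,q}}=\big\|(1+|k|)^s\|\Box_kf\|_{L^p(\R^d)}\big\|_{\ell^q_k},\qquad M_{p,q}=M^0_{p,q}.
\end{equation*}
We shall work in the Wiener algebra of almost periodic functions,
\begin{equation*}
\A=\Big\{f=\sum_{\xi\in\R^d}\hat f(\xi)e^{i\xi\cdot x}\;:\;\|f\|_{\A}=\sum_{\xi}|\hat f(\xi)|<\infty\Big\}\hookrightarrow M_{\infty,1}\hookrightarrow L^\infty,
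\end{equation*}
and we write $\langle f\rangle=\hat f(0)$ for the mean value. Both $\A$ and $M_{\infty,1}$ are Banach algebras on which $e^{it\Delta}$ is a strongly continuous group, and on $\A$ the group is isometric. Hence \eqref{eq:NLS} is locally well-posed in both spaces (cf. \cite{BenyiOkoudjou,OhAP}).

For $d\leq2$ the equation is energy-subcritical for every $m$, and solutions with data in $H^1$ are global. It is natural to ask whether the defocusing sign also makes the solutions in $M_{\infty,1}$ global. We show that it does not.

\begin{theorem}
\label{thm:Main}
Let $d=2$ and $m\geq10$. There are $u_0\in\A\cap C^\infty(\R^2)$ and $T_*\in(0,1]$ such that the solution to \eqref{eq:NLS} belongs to $C([0,T_*);\A)$ and satisfies
\begin{equation*}
\limsup_{t\uparrow T_*}|u(t,0)|=\infty .
\end{equation*}
In particular, \eqref{eq:NLS} is not globally well-posed in $M_{\infty,1}(\R^2)$.
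\end{theorem}

The scaling $u\mapsto\lambda^{1/m}u(\lambda^2t,\lambda x)$ multiplies the norm in $\A$ by $\lambda^{1/m}$. Moreover, a solution in the plane is a solution in every higher dimension. This gives the following consequence.

\begin{corollary}
\label{cor:Small}
Let $d\geq2$ and $m\geq10$. For every $\varepsilon>0$ there is $u_0\in\A\cap C^\infty(\R^d)$ with $\|u_0\|_\A=\varepsilon$ whose solution becomes unbounded at time $C_m\varepsilon^{-2m}$. Thus the lifespan provided by Picard iteration in $\A$ is sharp up to a constant.
\end{corollary}

Global well-posedness in modulation spaces for large data was listed as an open problem by Ruzhansky--Sugimoto--Wang \cite[Section~7]{RSW}, who single out $M_{2,1}$. For non-decaying data, global existence on the line was discussed by Oh \cite{OhAP} in $\A$ and by Dodson--Soffer--Spencer \cite{DSS1} for bounded data. Klaus \cite{Klaus1} highlighted the case of $M^s_{\infty,q}$ as a major open problem.

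The answers obtained so far for energy-subcritical defocusing equations are positive. Oh \cite{OhLP} treated a class of limit periodic data on the line for all $m$. For the cubic equation on the line and slowly decaying data, global results are due to Dodson--Soffer--Spencer \cite{DSS2}, Schippa \cite{Schippa}, and Klaus \cite{Klaus1}. Recently, Kotani--Wang--Xu--Zhang \cite{KWXZ} proved that this equation is globally well-posed in $M^5_{\infty,1}(\R)$, and Klaus \cite{Klaus2} reached $M_{\infty,1}(\R)$. Both proofs use complete integrability. Theorem \ref{thm:Main} shows that the result of \cite{Klaus2} does not extend to energy-subcritical defocusing equations in general.

Blow-up for defocusing equations is known in the energy-supercritical range, by the work of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}; see \cite{BCGS} for dimensions three to five. That range is empty for $d=2$. The almost periodic blow-up solutions of \cite{OhAP} concern the nonlinearity $|u|^p$, which is not gauge invariant. Dispersive blow-up \cite{BonaSaut} is a linear effect and cannot occur in $\A$. To our knowledge, Theorem \ref{thm:Main} is the first example of finite-time blow-up for an energy-subcritical defocusing NLS on $\R^d$ in a class in which the equation is locally well-posed.

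We have not optimized the bound on $m$. The theorem says nothing about $d=1$, about the cubic equation, or about $M_{p,1}$ with $p<\infty$. It also does not address $M^s_{\infty,1}$ with $s>0$: the datum is smooth, but we claim no uniform bounds on its derivatives.

\medskip

Our construction bears some resemblance to the picture behind Schippa's smoothing estimates in modulation spaces \cite[Section~3]{Schippa}. At frequency $L$ and for unit times, the relevant spatial scale is $L$. By Galilean invariance, the part of a solution that belongs to one unit cube is merely transported on this scale. Space-time norms of the sum are then governed by the square sum of the pieces, whereas the norm of $M_{\infty,1}$ sees neither $L$ nor the position of the pieces.

In \cite{Schippa} the passage to the square sum comes from decoupling or from a reverse square function estimate, and it gives upper bounds for free solutions. Here a square sum appears for the nonlinear flow and in lower bounds. Since we may choose the cubes generically and let $L\to\infty$, it comes from Khintchine's inequality. The mechanism has three parts.
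\begin{itemize}
\item[(1)] A very fast wave sees a given solution $U$ only through the means $\langle|U|^{2b}\rangle$. If $\langle|U|^{2m-2}\rangle$ is large for a short time, then even a small wave is subject to a strong cubic nonlinearity.
\item[(2)] During this time two pump waves amplify $N^{12}$ spatially separated seeds from size $N^{-13}$ to size $N^{-2}$. The resulting beams later meet at one point, where the square function has size $N^4$. This focus supplies the strong cubic nonlinearity for a further generation, with $N$ replaced by $N^4$.
\item[(3)] After sufficiently many generations, the whole configuration can be repeated so sparsely in space that it hardly perturbs $U$ before the last focus. That focus still produces a large mean as in (1), and we iterate.
\end{itemize}

Several ingredients come from earlier work. Geometric optics in Wiener algebras is due to Joly--M\'etivier--Rauch \cite{JMR} and, for NLS, to Carles--Dumas--Sparber \cite{CDS}. The transfer of mass along generically placed resonant rectangles goes back to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. The refocusing is a discrete version of the example in \cite{RogersSeeger} and \cite[Section~2]{Schippa}. Delayed amplifiers, each triggering the next, appear in Tao's work \cite{Tao} on an averaged Navier--Stokes equation.

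\medskip

\emph{Outline of the paper.} In Section \ref{section:Superposition} we derive a transport system for fast waves and show that its solutions give rise to solutions of \eqref{eq:NLS}. In Section \ref{section:Amplification} we analyze one generation, and in Section \ref{section:Cascade} we chain finitely many generations. Theorem \ref{thm:Main} is proved in Section \ref{section:Blowup}. From now on $d=2$ and $m\geq10$. Implicit constants depend only on $m$.

\section{Superposing fast waves on a solution}
\label{section:Superposition}

\subsection{Stability in the Wiener algebra}
We need to allow time-dependent coefficients:
\begin{equation}
\label{eq:General}
i\partial_tu+\Delta u=F(t,u)=\sum_{q=0}^m\beta_q(t)|u|^{2q}u,\qquad u(t_0)=f.
\end{equation}
Solutions are understood in the sense of Duhamel's formula.

\begin{lemma}
\label{lem:Stability}
Let $\sum_q\|\beta_q\|_{L^1([t_0,t_1])}\leq A$. Let $\tilde u\in C([t_0,t_1];\A)$ satisfy $\|\tilde u(t)\|_\A\leq B$ and
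\begin{equation*}
\Big\|\tilde u(t)-e^{i(t-t_0)\Delta}f+i\int_{t_0}^te^{i(t-s)\Delta}F(s,\tilde u(s))\,ds\Big\|_\A\leq\varepsilon\leq\varepsilon_0(A,B)
\end{equation*}
for all $t$. Then the solution to \eqref{eq:General} exists on $[t_0,t_1]$, and $\|u(t)-\tilde u(t)\|_\A\leq C(A,B)\varepsilon$.
\end{lemma}
\begin{proof}
As long as $\|u\|_\A\leq B+1$, the algebra property gives
$\|F(t,u)-F(t,\tilde u)\|_\A\leq C(B)\sum_q|\beta_q(t)|\,\|u-\tilde u\|_\A$.
The claim follows from Gr\"onwall's inequality and local well-posedness.
\end{proof}

Duhamel's formula also shows that $\sum_\xi\sup_t|\hat u(t,\xi)|<\infty$ for every solution on a compact interval.

\subsection{The profile system}
Consider finitely many indices $\alpha$, which we call \emph{pairs}. Each pair belongs to a \emph{generation} $j(\alpha)\in\{1,\dots,J\}$. Every generation has a drift $s_j\in\R$, and every pair has a speed $v_\alpha>0$. The speeds within one generation are distinct. To amplitudes $a_\alpha^\pm(t,X)$, $X\in\R$, we associate
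\begin{equation*}
V=\sum_\alpha V_\alpha,\qquad V_\alpha=e^{i\psi_{j(\alpha)}}\big(a_\alpha^+e^{i\varphi_\alpha}+a_\alpha^-e^{-i\varphi_\alpha}\big),\qquad\rho=\sum_{\alpha,\pm}|a_\alpha^\pm|^2.
\end{equation*}
Here the angles $\psi_j,\varphi_\alpha$ are independent and uniformly distributed, and $\E$ denotes the average over them. The \emph{profile system} with real coefficients $g_q(t,X)$ is
\begin{equation}
\label{eq:Profile}
i\big(\partial_t+(s_{j(\alpha)}\pm v_\alpha)\partial_X\big)a_\alpha^\pm=\sum_{q=0}^mg_q\,\cN^\pm_{q,\alpha},\qquad
\cN^\pm_{q,\alpha}=\E\big[|V|^{2q}Ve^{-i\psi_{j(\alpha)}\mp i\varphi_\alpha}\big].
\end{equation}
All coefficients and solutions will be continuous together with all their $X$-derivatives, and solutions will have compact support. The system is semilinear hyperbolic. Hence solutions are unique, persist as long as they stay bounded, and depend continuously on the data and the coefficients. Since $\sum\overline{a^\pm_\alpha}\cN^\pm_{q,\alpha}$ is real, $\int\rho\,dX$ is conserved.

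Given the $\psi_j$, the $V_\alpha$ are independent and symmetric. The inequalities of Jensen and Khintchine therefore give the square function equivalence
\begin{equation}
\label{eq:Khintchine}
\rho^b\leq\E|V|^{2b}\lesssim\rho^b\qquad(1\leq b\leq m).
\end{equation}
We record four algebraic facts. The first three concern a single generation.

\begin{itemize}
\item[(N1)] In the definition of $\cN^\pm_{q,\alpha}$ we may replace $|V|^{2q}V$ by $|V|^{2q}V-|V-V_\alpha|^{2q}(V-V_\alpha)$, because $V-V_\alpha$ does not depend on $\varphi_\alpha$. In particular, $\cN^\pm_{q,\alpha}$ vanishes where $a_\alpha^+=a_\alpha^-=0$.
\item[(N2)] We have $\cN^\pm_{0,\alpha}=a^\pm_\alpha$, and expanding the product gives
\[
\cN^\pm_{1,\alpha}=(2\rho-|a_\alpha^\pm|^2)a_\alpha^\pm+2\,\overline{a_\alpha^\mp}\sum_{\beta\neq\alpha}a_\beta^+a_\beta^-.
\]
\item[(N3)] Suppose that all $a_\beta^-$ vanish at a point. Then all $\cN^-_{q,\alpha}$ vanish there, as the substitution $(\psi,\varphi_\beta)\mapsto(\psi+s,\varphi_\beta-s)$ shows. Moreover, the angles $\psi+\varphi_\beta$ are independent, so $\cN^+_{q,\alpha}$ equals $a_\alpha^+$ times a real polynomial in the $|a_\beta^+|^2$. The same holds with the signs exchanged. In either case we call the generation \emph{one-sided} at that point.
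\item[(N4)] Put $c_q=\binom{m+1}{q+1}\binom mq$, and let $g_q=c_q\mu_{m-q}(t)$ with $\mu_0=1$. Let $Z$ be the sum of the $V_\alpha$ outside generation $j$. It is rotation invariant and independent of generation $j$. Averaging over $Z$ first, we see that the equations for generation $j$ form a profile system with one generation and coefficients
\begin{equation}
\label{eq:Background}
\sum_{a+b=m-q}c_{q,a,b}\,\mu_a(t)\,\E|Z(t,X)|^{2b}\qquad(0\leq q\leq m),
\end{equation}
with constants $c_{q,a,b}>0$. The moments of $Z$ are determined by those of the individual generations.
\end{itemize}

\subsection{From profiles to solutions}
Let $P>0$. We couple a function $U\in C([0,S];\A)$ to amplitudes supported in $|X|\leq P/4$ by requiring
\begin{gather}
\label{eq:U}
i\partial_tU+\Delta U=\sum_{q=0}^mc_q\gamma_{m-q}(t)|U|^{2q}U,\\
\label{eq:a}
(a_\alpha^\pm)\text{ solves \eqref{eq:Profile} with }g_q=c_q\mu_{m-q}(t),\\
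\label{eq:Moments}
\mu_0=\gamma_0=1,\qquad\mu_b=\langle|U|^{2b}\rangle,\qquad\gamma_b=\frac1P\int\E|V|^{2b}dX\qquad(1\leq b\leq m).
\end{gather}
To realize this system within \eqref{eq:NLS}, we attach to $a_\alpha^\pm$ the \emph{carrier}
\begin{equation*}
k_\alpha^\pm=\big(s_j/2,\;p_j\big)\pm\Big(v_\alpha/2,\;\sqrt{r_j-v_\alpha^2/4}\Big),\qquad j=j(\alpha),
\end{equation*}
with parameters $p_j\in\R$ and large $r_j$. Thus the pairs of a generation are diameters of a circle.

Given a finite list of carriers $k_\iota$ with signs, let $k=\sum\pm k_\iota$ and $E=\sum\pm|k_\iota|^2$. Let $\sigma_j$ be the signed number of entries from generation $j$. Let $d_\alpha$ be the signed number of entries $k_\alpha^+$ minus the signed number of entries $k_\alpha^-$. Then $k$ and $E$ are linear functions of $(\sigma,d)$. The corresponding monomial in $V$ and $\overline V$ has the phase $\sum\sigma_j\psi_j+\sum d_\alpha\varphi_\alpha$.

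\begin{lemma}
\label{lem:Generic}
For almost every choice of $(p_j,r_j)_j$ the following holds for all lists. If $k=0$, then $(\sigma,d)=0$. If $\sum\sigma_j=1$ and $E=|k|^2$, then $(\sigma,d)$ is that of a single carrier.
\end{lemma}
\begin{proof}
There are countably many vectors $(\sigma,d)$, and $k$ and $E$ are real analytic in the parameters. It thus suffices to consider equalities that hold identically.

By analytic continuation in $r_j$ around $v_\alpha^2/4$, an identity remains true when we change the sign of any single square root. For $k=0$ this gives $d=0$, and then $\sigma=0$ by varying the $p_j$. If $E=|k|^2$, we set all $p_j=0$ and obtain
\[
\sum_j\sigma_jr_j=\Big(\sum_\alpha d_\alpha\sqrt{r_{j(\alpha)}-v_\alpha^2/4}\Big)^2+\text{const}.
\]
Averaging over the signs of the roots gives $\sigma_j=\sum_{j(\alpha)=j}d_\alpha^2$. Since $\sum\sigma_j=1$, the claim follows.
\end{proof}

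Fix such parameters. Fix also a unit vector $\omega$ that is not orthogonal to any non-zero element of the countable group generated by $e_1=(1,0)$, the carriers, and the frequencies of $U$. We extend the amplitudes $P$-periodically and set
\begin{equation}
\label{eq:FastWave}
\begin{split}
y_L(t,x)&=\sum_{\alpha,\pm}a_\alpha^\pm(t,x_1/L)\,e^{i(Lk_\alpha^\pm\cdot x-L^2|k_\alpha^\pm|^2t)},\\
z_L(t,x)&=e^{i(H\omega\cdot x-H^2t)}\,y_L(t,x-2Ht\omega+x_L).
\end{split}
\end{equation}
Here $H=H_L\in[L^4,2L^4]$ and $x_L\in\R^2$ are arbitrary.

Let $\|a\|_{\A_P}$ denote the sum of the moduli of the Fourier coefficients of the $P$-periodic extension of $a$. Then $\|z_L(t)\|_\A\leq\sum\|a_\alpha^\pm(t)\|_{\A_P}$ for all $L$. If $a$ is supported in an interval of length $\ell\leq P$, then
\begin{equation}
\label{eq:Bernstein}
\|a\|_{\A_P}\lesssim\|a\|_{L^\infty}+\ell\|a'\|_{L^\infty}.
\end{equation}
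To see this, estimate the frequencies below $1/\ell$ trivially and the others by Cauchy--Schwarz and Parseval.

\begin{proposition}
\label{prop:Superposition}
Suppose that \eqref{eq:U}--\eqref{eq:Moments} hold on $[0,S]$. For large $L$, the solution $u_L$ to \eqref{eq:NLS} with datum $U(0)+z_L(0)$ exists on $[0,S]$. As $L\to\infty$ we have, uniformly in $t$ and for $1\leq b\leq m$,
\begin{equation*}
\|u_L-U-z_L\|_\A\to0,\qquad\langle|y_L|^{2b}\rangle\to\gamma_b,\qquad\langle|u_L|^{2b}\rangle\to\sum_{l=0}^b\binom bl^2\mu_{b-l}\gamma_l.
\end{equation*}
\end{proposition}
\begin{proof}
Expand $U$ and the amplitudes in Fourier series and multiply out $|U+z_L|^{2m}(U+z_L)$. Up to a unimodular constant, each term has the form $c(t)e^{i(\zeta\cdot x-\Theta t)}$. The functions $c$ are continuous and independent of $L$, and their suprema are summable.

For a given term, count conjugated factors negatively. Let $s$ be the signed number of factors from $z_L$, and let $k$ and $E$ belong to their carriers. Let $\xi$ and $l$ be the signed sums of the frequencies taken from $U$ and from the amplitudes. With $\eta=Lk+le_1/L$ we have $\zeta=sH\omega+\xi+\eta$ and $\Theta=sH^2+2H\omega\cdot\eta+L^2E$. Hence
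\begin{equation*}
|\zeta|^2-\Theta=(s^2-s)H^2+2H\omega\cdot\big(s\xi+(s-1)\eta\big)+|\xi+\eta|^2-L^2E.
\end{equation*}
By the choice of $\omega$ and since $H\sim L^4$, the modulus of this expression tends to infinity except in two cases:
\begin{equation*}
s=0,\ k=0,\ l=0,\qquad\text{or}\qquad s=1,\ \xi=0,\ E=|k|^2.
\end{equation*}
By Lemma \ref{lem:Generic}, the terms of the first kind sum to the right-hand side of \eqref{eq:U}. The terms of the second kind sum to the function obtained from \eqref{eq:FastWave} on replacing $a_\alpha^\pm$ by $\sum_qc_q\mu_{m-q}\cN^\pm_{q,\alpha}$. By Galilean invariance and \eqref{eq:a}, this function equals $(i\partial_t+\Delta)z_L$ up to the contribution of $L^{-2}\partial_X^2a_\alpha^\pm$, which tends to zero in $\A$.

The Duhamel integral of any other term has norm $|\int_0^tc(t')e^{it'(|\zeta|^2-\Theta)}dt'|$. This tends to zero uniformly in $t$ by the Riemann--Lebesgue lemma. Dominated convergence and Lemma \ref{lem:Stability} now give the existence of $u_L$ and the first limit.

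Finally, expand $|y_L|^{2b}$ and $|U+z_L|^{2b}$ in the same way. A fixed term has non-zero frequency for all large $L$ unless $s$, $k$, $\xi$ and $l$ all vanish. The other two limits follow from Lemma \ref{lem:Generic} and dominated convergence.
\end{proof}

\section{Amplification of a single generation}
\label{section:Amplification}
Fix an even function $\chi\in C_c^\infty((-1,1))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]$. For a large integer $N$ put
\begin{equation*}
n=N^{12},\qquad R=10^4n,\qquad\tau=\tau(N)=N^{4-2m}\leq N^{-16},\qquad\theta=\tfrac{11}{\sqrt3}\log N.
\end{equation*}
We consider one generation with drift zero. It consists of the \emph{pumps} $h^\pm=a_0^\pm$ and the \emph{beams} $a_\alpha^\pm$, $1\leq\alpha\leq n$, with speeds
\begin{equation*}
v_0=R/\tau,\qquad v_\alpha=100N(n+\alpha).
\end{equation*}
The time interval is $[t_-,t_+]\subseteq[-1,1]$ with $t_-\leq-2\tau$ and $t_+\geq1/N$. At time $t_-$ we prescribe
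\begin{equation}
\label{eq:Data}
h^\pm=\delta\chi\Big(\frac{X\mp v_0t_-}{R}\Big),\qquad a_\alpha^+=N^{-13}\chi\big(X-v_\alpha(t_--1/N)\big),\qquad a_\alpha^-=0.
\end{equation}
The beams will essentially stay in the tubes
\begin{equation*}
\cT_\alpha^\pm=\{(t,X):|X+v_\alpha/N\mp v_\alpha t|\leq2\}.
\end{equation*}
The axes of all the tubes $\cT_\alpha^+$ pass through the \emph{focus} $(1/N,0)$. Let
\begin{gather*}
I_0=[-\tau/10,\tau/10],\qquad I=[-2\tau,2\tau],\qquad t_1=\tfrac2{3N},\\
\Omega=\{(t,X):t_-\leq t\leq t_1,\ |X|\leq5R+v_0|t|\},
\end{gather*}
and write $g^*(t)=\sup\{|g(t,X)|:(t,X)\in\Omega\}$. We assume that $g_q\geq0$ and impose the following conditions:
\begin{itemize}
\item[(G1)] $N^{-1}\leq\delta\leq1$, $\ \delta^2\int_{I_0}g_1(t,0)\,dt=\theta$, and $\delta^4\int_{I_0}g_q^*\,dt\lesssim N^{-2}$ for $q\geq2$.
\item[(G2)] For $q\geq1$ we have $g_q^*\lesssim N^{1/2}$ on $[-2\tau,t_1]\setminus I_0$, and $\int_{t_-}^{-2\tau}g_q^*\,dt\lesssim N$.
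\item[(G3)] For $q\geq0$ we have $\int_{t_-}^{t_1}(\partial_Xg_q)^*\,dt\lesssim N^{-14}$.
\end{itemize}
No bounds are imposed outside $\Omega$.

\begin{proposition}
\label{prop:Gate}
Suppose that $N$ is large in terms of $m$ and the constants in {\rm(G1)--(G3)}. Then the solution to \eqref{eq:Profile} with data \eqref{eq:Data} exists on $[t_-,t_+]$. It has the following properties, with absolute constants.
\begin{itemize}
\item[(A)] For $t\leq t_1$ it is supported in $\Omega$. For $t\geq t_1$ it is one-sided at every point, and all moduli are constant along characteristics. In particular, the functions $\E|V|^{2b}$ depend on the $g_q$ only through their restrictions to $\Omega$.
\item[(B)] We have $\rho(t,X)\lesssim\delta^2+N^{-4}\,\#\{\alpha:(t,X)\in\cT_\alpha^+\}$. Consequently,
\begin{equation}
\label{eq:Density}
\rho(t,X)\lesssim\delta^2+\min\big(N^8,\ N^{-5}|t-1/N|^{-1}\big).
\end{equation}
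\item[(C)] For $t\geq t_1$ we have $\sum_{\alpha\geq 0,\pm}|\partial_X|a_\alpha^\pm|^2|\lesssim N^{74}$, and for $\alpha\geq1$
\begin{equation*}
|a_\alpha^+(t,X)|\geq\tfrac12N^{-2}\quad\text{if }|X-v_\alpha(t-1/N)|\leq\tfrac13.
\end{equation*}
\item[(D)] For $t\leq2\tau$ we have $\sum_{\alpha\geq0,\pm}|a_\alpha^\pm|\lesssim\delta$ and $|\partial_Xa_\alpha^\pm|\leq N^{64}$.
\end{itemize}
\end{proposition}

\begin{proof}
We multiply all amplitudes by a common phase depending only on $t$, which replaces $g_0$ by $g_0(t,X)-g_0(t,0)$.

\smallskip
\emph{Step 1: $t\leq-2\tau$.} Under free transport the pumps lie on opposite sides of the origin in $|X|\geq R/2+v_0|t|/4$. The beams lie in $|X|\leq1+200n(1+N|t|)$, and their centers are at least $100$ apart. So all supports are disjoint. By (N1) and (N3), each amplitude $a$ solves $i\dot a=\sum_qg_q|a|^{2q}a$ along its characteristics. Its modulus is transported, and its phase is $-\sum_q|a|^{2q}\int g_q\,dt$.

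By (G2) and (G3) we obtain $|\partial_Xa_\alpha^+|\lesssim N^{-13}$ for $\alpha\geq1$, and $|\partial_Xh^\pm|\lesssim1$. Since $RN^{-14}\lesssim N^{-2}$, there are also constants $\omega_\pm\in\R$ such that at time $t=-2\tau$
\begin{equation}
\label{eq:Plateau}
h^\pm=\delta e^{i\omega_\pm}(1+O(N^{-2}))\qquad\text{for }|X\mp v_0t|\leq R/2.
\end{equation}

\emph{Step 2: $t\in I$.} Put $\kappa(t)=\delta^2g_1(t,0)1_{I_0}(t)$ and $\vartheta(t)=\int_{-2\tau}^t\kappa$. Then $0\leq\vartheta\leq\theta$ and $e^{\sqrt3\theta}=N^{11}$. We make the bootstrap assumption
\begin{equation}
\label{eq:Bootstrap1}
|h^\pm|\leq2\delta,\qquad|a_\alpha^\pm|\leq2N^{-13}e^{\sqrt3\vartheta(t)}\quad(\alpha\geq1).
\end{equation}
In particular, $|a_\alpha^\pm|\leq2N^{-2}\leq2\delta/N$.

By (N1), the support of the pair $\alpha$ spreads with speed at most $v_\alpha$, and $v_\alpha\tau\lesssim N^{-3}$. Hence this support stays within distance $1+O(N^{-3})$ of $-100(n+\alpha)$. These sets are disjoint and contained in $[-201n,-99n]$. Thus at most one pair of beams is present near any point, and $|V|\lesssim\delta$.

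Below, $\epsilon(t)$ denotes a non-negative function with $\int_I\epsilon\lesssim\theta N^{-2}$. By (G1)--(G3) we may choose it to dominate the functions
\[
\kappa N^{-2},\qquad R(\partial_Xg_q)^*\ \ (q\geq0),\qquad g_q^*1_{I\setminus I_0}\ \ (q\geq1),\qquad\delta^4g_q^*\ \ (q\geq2).
\]
By (N2), the pumps satisfy
\begin{equation}
\label{eq:Pump}
i(\partial_t\pm v_0\partial_X)h^\pm=\kappa\delta^{-2}\big(|h^\pm|^2+2|h^\mp|^2\big)h^\pm+O(\delta\epsilon).
\end{equation}
The main term does not change the modulus, so
\begin{equation}
\label{eq:PumpModulus}
|h^\pm|=\delta\chi\big((X\mp v_0t)/R\big)+O(\delta\theta N^{-2}).
\end{equation}
Let $t\in I_0$ and $|X|\leq R/10$. During $I_0$ the backward pump characteristics from $(t,X)$ stay in $|X|\leq3R/10$, where both cutoffs in \eqref{eq:PumpModulus} equal one. Integrating \eqref{eq:Pump} and using \eqref{eq:Plateau}, we find at such points
\begin{equation*}
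h^\pm=\delta e^{i\omega_\pm-3i\vartheta(t)}\big(1+O(\theta^2N^{-2})\big).
\end{equation*}

Fix $\alpha\geq1$ and write $a_\alpha^\pm=e^{i(\omega_++\omega_-)/2-3i\vartheta}b^\pm$. By (N1), (N2) and \eqref{eq:Bootstrap1},
\begin{equation}
\label{eq:Beam}
i(\partial_t\pm v_\alpha\partial_X)b^\pm=\kappa\big(b^\pm+2\overline{b^\mp}\big)+O\big(\tilde\epsilon\,N^{-13}e^{\sqrt3\vartheta}\big),
\end{equation}
where $\tilde\epsilon=\epsilon+\theta^2N^{-2}\kappa+v_\alpha$ satisfies $\int_I\tilde\epsilon\lesssim\theta^3N^{-2}$. Let $b_0(X)=b^+(-2\tau,X)$. Without the transport and the error term, the solution is
\begin{equation*}
\tilde b^+=\Big(\cosh(\sqrt3\vartheta)-\frac i{\sqrt3}\sinh(\sqrt3\vartheta)\Big)b_0,\qquad\tilde b^-=-\frac{2i}{\sqrt3}\sinh(\sqrt3\vartheta)\,\overline{b_0}.
\end{equation*}
We have $|\tilde b^\pm|\leq N^{-13}e^{\sqrt3\vartheta}$. Since $|b_0'|\lesssim N^{-13}$, the functions $\tilde b^\pm$ satisfy \eqref{eq:Beam} as well.

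Let $r(t)=\max_\pm\|b^\pm(t)-\tilde b^\pm(t)\|_{L^\infty}$. The diagonal term in \eqref{eq:Beam} does not affect moduli. Integration along characteristics therefore gives
\[
r(t)\leq\int_{-2\tau}^t\big(2\kappa r+C\tilde\epsilon N^{-13}e^{\sqrt3\vartheta}\big)\,dt'.
\]
We have $e^{(2-\sqrt3)\theta}\leq N^{1.71}$. Hence Gr\"onwall's inequality yields
\begin{equation*}
r(t)\lesssim\theta^3N^{-15}e^{2\vartheta(t)}\leq\theta^3N^{-0.29}\cdot N^{-13}e^{\sqrt3\vartheta(t)}.
\end{equation*}
Together with \eqref{eq:PumpModulus} this improves \eqref{eq:Bootstrap1}, so the solution exists on $I$. At time $t=2\tau$ we obtain
\begin{equation}
\label{eq:Lower}
|a_\alpha^+|=\big(3^{-1/2}+o(1)\big)N^{-2}\qquad\text{for }|X-v_\alpha(t-1/N)|\leq\tfrac13.
\end{equation}

Next, let $D(t)$ be the maximum of $\|\partial_Xa_\alpha^\pm(t)\|_{L^\infty}$ over $\alpha\geq0$ and both signs. We know that $|h^\pm|\leq(1+o(1))\delta$ and that the beams have size $o(\delta)$. By (N2), $|\partial_X\cN^\pm_{1,\alpha}|$ is at most $(9+o(1))\delta^2D$ for the pumps and $(6+o(1))\delta^2D$ for the beams. For $q\geq2$ we have $|\partial_X\cN_{q,\alpha}^\pm|\lesssim\delta^4D$. Differentiating \eqref{eq:Profile} and using (G3), we get
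\[
D(t)\leq C+\int_{-2\tau}^t(10\kappa+C\epsilon)D\,dt'.
\]
So $D\lesssim e^{10\theta}\leq N^{63.6}$ on $I$. This proves (D).

\smallskip
\emph{Step 3: $2\tau\leq t\leq t_1$.} Small remnants of the pumps may still be present among the beams, so we have to allow for tails. Let $w_\alpha^\pm=1$ on $\cT_\alpha^\pm$ and $w_\alpha^\pm=N^{-12}$ elsewhere. This weight is constant along the characteristics of $a_\alpha^\pm$. Tubes with the same sign are disjoint at the present times, so $\sum_{\alpha,\pm}w_\alpha^\pm\leq4$. We make the bootstrap assumption
\begin{equation}
\label{eq:Bootstrap2}
|h^\pm|\leq3\delta,\quad|\partial_Xh^\pm|\leq N^{64},\quad|a_\alpha^\pm|\leq3N^{-2}w_\alpha^\pm,\quad|\partial_Xa_\alpha^\pm|\leq N^{64}w_\alpha^\pm\quad(\alpha\geq1).
\end{equation}
By Step 2, it holds at $t=2\tau$ with the right-hand sides multiplied by $2/3$. It implies $|V|\lesssim\delta$ and $|\partial_XV|\lesssim N^{64}$. For $q\geq1$ we deduce $|\cN^\pm_{q,0}|\lesssim\delta$ and $|\partial_X\cN^\pm_{q,0}|\lesssim N^{64}$. For $\alpha\geq1$, (N1) gives
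\begin{equation*}
N^2|\cN^\pm_{q,\alpha}|+N^{-64}|\partial_X\cN^\pm_{q,\alpha}|\lesssim w_\alpha^++w_\alpha^-.
\end{equation*}
A characteristic of $a_\alpha^\pm$ spends time at most $N^{-13}$ in $\cT_\alpha^\mp$. Along it we therefore have
\[
\int_{2\tau}^{t_1}(w_\alpha^++w_\alpha^-)\,dt\lesssim N^{-1}w_\alpha^\pm.
\]
The term $q=0$ is a real potential, and the terms containing $\partial_Xg_q$ contribute $O(N^{-14})$ to the derivatives. By (G2), each quantity in \eqref{eq:Bootstrap2} thus changes along its characteristics by at most $O(N^{-1/2})$ times its asserted bound. Hence \eqref{eq:Bootstrap2} and \eqref{eq:Lower} hold up to time $t_1$.

At time $-2\tau$ the support is contained in $|X|\leq3R$, and it spreads with speed at most $v_0$. So it stays in $\Omega$ up to time $t_1$.

\smallskip
\emph{Step 4: the interaction ends.} All speeds are at least $c=100Nn$. For $2\tau\leq t\leq t_1$ consider the regions
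\begin{equation*}
Q_{\rm left}=\{X\leq-150n+c(t-t_1)\},\qquad Q_{\rm right}=\{X\geq-150n-c(t-t_1)\}.
\end{equation*}
At time $2\tau$ they are contained in $\{X<-216n\}$ and $\{X>-84n\}$, so the beams vanish there. The pump $h^+$ also vanishes on $Q_{\rm left}$ at that time. Indeed, its backward characteristics meet no beam during $I$, and they start outside the support of $h^+$. By (N3), $h^+$ remains zero along them.

Backward characteristics of the amplitudes $a_\alpha^+$, $\alpha\geq0$, do not leave $Q_{\rm left}$. By (N3) we have $|\cN^+_{q,\alpha}|\leq C(N)\max_\beta|a_\beta^+|$. Gr\"onwall's inequality shows that all $a_\alpha^+$ vanish on $Q_{\rm left}$. In the same way, all $a_\alpha^-$ vanish on $Q_{\rm right}$.

Thus at time $t_1$ the right-moving amplitudes are supported in $X\geq-150n$, and the left-moving ones in $X\leq-150n$. Free transport keeps this configuration one-sided. By (N3), we continue the solution to time $t_+$ by transporting the moduli and integrating the resulting real potentials along characteristics. This proves (A).

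The bounds for $|a_\alpha^\pm|$ and $\partial_X|a_\alpha^\pm|^2$ given by \eqref{eq:Lower} and \eqref{eq:Bootstrap2} persist for $t\geq t_1$, which proves (C). The beams $a_\alpha^-$ vanish for $t\leq-2\tau$, and their tubes are disjoint afterwards. This gives the first bound in (B). The axes of the tubes $\cT_\alpha^+$ have spacing $100N|t-1/N|$, which gives \eqref{eq:Density}.
\end{proof}

\section{A cascade of generations}
\label{section:Cascade}
The following definition describes a background that is able to start the first generation. The constant $N_0=N_0(m)$ is large.

\begin{definition}
\label{def:Pulse}
Let $0<\delta\leq1$, let $N\geq N_0$ be an integer, and let $\frac14\leq T\leq1-\frac4N$. Put
\[
T^\sharp=T+\sum_{j\geq0}N^{-4^j}<T+\frac2N.
\]
Continuous functions $\mu_1,\dots,\mu_m\geq0$ on an interval containing $[0,T^\sharp]$ form a \emph{$(T,N,\delta)$-pulse} if
\begin{gather*}
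\delta^{-2}\log N<\int_{|t-T|\leq\tau(N)/10}\mu_{m-1}\,dt<N,\\
\int_{|t-T|\leq\tau(N)/10}\mu_b\,dt<N^{-2}\qquad(1\leq b\leq m-2),\\
\mu_b(t)<N^{1/2}\quad\text{for }t\in[0,T^\sharp]\text{ with }|t-T|\geq\tau(N)/10\qquad(1\leq b\leq m-1).
\end{gather*}
\end{definition}

These conditions are stable under small uniform perturbations on $[0,T^\sharp]$. They imply $N^{-1}\leq\delta$.

\begin{proposition}
\label{prop:Cascade}
Let $T,N,\delta$ be as above, and let $T^\sharp\leq S\leq1$. For each $J\geq2$ there is a family of $J$ generations, with speeds and drifts depending only on $N$ and $J$, and a number $P_J\geq1$, with the following property. For every $(T,N,\delta)$-pulse $\mu$ on $[0,S]$ there is a solution $a[\mu]$ of \eqref{eq:a} on $[0,S]$, supported in $|X|\leq P_J/4$ and depending continuously on $\mu$ in the uniform norms, such that:
\begin{itemize}
\item[(A)] $P_J^{-1}\int_0^S\int\E|V|^{2m-2}\,dX\,dt\to\infty$ as $J\to\infty$, uniformly in $\mu$.
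\item[(B)] $\int\rho\,dX\lesssim N^{12}$. For $\eta>0$ and $|t-T^\sharp|\geq\eta$ we have $\rho\leq C(N,\eta)$.
\item[(C)] Let $P\geq P_J$. Then $\sum\|a_\alpha^\pm(0)\|_{\A_P}\lesssim\delta$. For $t\leq T+2\tau(N)$ we have $\sum|a_\alpha^\pm(t,X)|\lesssim\delta$ and $\sum\|a_\alpha^\pm(t)\|_{\A_P}\leq C(N)$.
\end{itemize}
The constants in {\rm(B)} and {\rm(C)} are independent of $J$ and $\mu$.
\end{proposition}

Each generation will fly through the focus of the preceding one. The passage is so fast that it acts as a short pulse.

\begin{proof}
\emph{Step 1: geometry.} Put $N_1=N$, $T_1=T$, $\lambda_1=1$, $s_1=0$, $\ell_1=0$, and write $\tau_j=\tau(N_j)$. For $j\geq2$ define
\begin{gather*}
N_j=N_{j-1}^4,\qquad T_j=T_{j-1}+1/N_{j-1},\qquad\lambda_j=N_j^{-35}\lambda_{j-1},\\
s_j=100\lambda_{j-1}/\tau_j,\qquad\ell_j(t)=\ell_{j-1}(T_j)+s_j(t-T_j).
\end{gather*}
Generation $j$ is the configuration of Section \ref{section:Amplification} with parameter $N_j$ and a pump amplitude $\delta_j$ to be chosen, written in the variables
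\[
\big(t-T_j,\ (X-\ell_j(t))/\lambda_j\big).
\]
It has drift $s_j$ and speeds $\lambda_jv_\alpha$, and its data are prescribed at $t=0$. Its focus is $(T_{j+1},\ell_j(T_{j+1}))$. Let $\Omega_j$ denote its region $\Omega$ in the original variables.

Let $\bar s_j$ be the largest modulus of a velocity in the generations $1,\dots,j$. We have $\bar s_1=10^4N^{2m+8}$ and $s_2=100N^{8m-16}$. For $j\geq2$ the pump speed of generation $j$ is $100N_j^{-23}s_j$, and $s_{j+1}/s_j=N_j^{6m-47}$. Consequently,
\begin{equation}
\label{eq:Speeds}
\bar s_j\leq2s_j,\qquad s_j\gtrsim N_{j-1}^{13}\,\bar s_{j-1}\qquad(j\geq2).
\end{equation}
The supports of the generations $k<j$, and the regions $\Omega_k$, lie in a strip $|X|\leq C\bar s_{j-1}$. On the other hand,
\begin{equation}
\label{eq:Distance}
|X-\ell_{j-1}(T_j)|\geq\tfrac12s_j|t-T_j|\geq5\lambda_{j-1}\qquad\text{if }(t,X)\in\Omega_j,\ |t-T_j|\geq\tau_j/10.
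\end{equation}
The tubes $\cT_\alpha^+$ of generation $j-1$ lie within distance $2\lambda_{j-1}+\bar s_{j-1}|t-T_j|$ of $\ell_{j-1}(T_j)$. From \eqref{eq:Speeds} and \eqref{eq:Distance} we draw two conclusions:
\begin{itemize}
\item[(a)] $\Omega_j$ meets the strip only at times with $|t-T_j|\lesssim N_{j-1}^{-13}$. These times are later than $T_k+\frac2{3N_k}$ for all $k<j$. In particular, $\Omega_j\cap\Omega_k=\emptyset$.
\item[(b)] $\Omega_j$ meets the tubes $\cT_\alpha^+$ of generation $j-1$ only for $|t-T_j|\leq\tau_j/10$.
\end{itemize}

\emph{Step 2: induction on the generations.} We first solve for generation $j$ with the coefficients \eqref{eq:Background}, where $Z$ consists of the earlier generations only. We define $\delta_j$ by the equality in (G1).

For $j=1$ the coefficients are $c_q\mu_{m-q}(t)$. Since $c_1\geq11/\sqrt3$, Definition \ref{def:Pulse} gives $N^{-1}\leq\delta_1\leq\delta$, and it gives (G1)--(G3).

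Let $j\geq2$, and suppose that Proposition \ref{prop:Gate} applies to the earlier generations, with $\delta_k^2\sim N_k^{-2}\log N_k$ for $2\leq k<j$. Let $\rho_k$ be the density $\rho$ of generation $k$, and $\rho_{<j}=\sum_{k<j}\rho_k$. At the times in (a) and for $k\leq j-2$ we have $t-T_{k+1}\geq N_k^{-4}/2$. So $\rho_k\lesssim\delta_k^2+N_k^{-1}$ by \eqref{eq:Density}. Using (b) and Proposition \ref{prop:Gate}(B) for $k=j-1$, we find on $\Omega_j$
\begin{equation}
\label{eq:UpperDensity}
\rho_{<j}\lesssim\begin{cases}N_{j-1}^8=N_j^2,&|t-T_j|\leq\tau_j/10,\\1,&\text{otherwise}.\end{cases}
\end{equation}
If $|t-T_j|\leq\tau_j/400$, the point $\ell_j(t)$ is within distance $\lambda_{j-1}/3$ of the axes of all tubes $\cT_\alpha^+$ of generation $j-1$. Proposition \ref{prop:Gate}(C) then gives
\begin{equation}
\label{eq:LowerDensity}
\rho_{<j}(t,\ell_j(t))\geq N_j^2/4.
\end{equation}

For $0\leq a\leq m-1$ we have $\mu_a\leq N^{1/2}$ on $[T_j-2\tau_j,T^\sharp]$ and $\int_0^{T^\sharp}\mu_a\,dt\lesssim N$. Together with \eqref{eq:Khintchine} and \eqref{eq:UpperDensity} this proves (G2). Using \eqref{eq:LowerDensity} as well, we obtain in the variables of generation $j$
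\begin{equation*}
\int_{I_0}g_1(t,0)\,dt\sim\tau_jN_j^{2m-2}=N_j^2,\qquad\int_{I_0}g_q^*\,dt\lesssim\tau_jN_j^{2m-4}=1\quad(q\geq2).
\end{equation*}
Hence $\delta_j^2\sim N_j^{-2}\log N_j$, and (G1) holds.

By (a), the earlier generations are one-sided whenever they meet $\Omega_j$. There $\E|Z|^{2b}$ is a homogeneous polynomial of degree $b$ in the squared moduli, with bounded coefficients. By Proposition \ref{prop:Gate}(C),
\[
|\partial_X\E|Z|^{2b}|\lesssim\rho_{<j}^{b-1}N_{j-1}^{74}/\lambda_{j-1}\qquad(b\geq1).
\]
We pass to the variables of generation $j$ and use \eqref{eq:UpperDensity} to get
\begin{equation*}
\int(\partial_Xg_q)^*\,dt\lesssim\frac{\lambda_j}{\lambda_{j-1}}N_{j-1}^{74}\big(\tau_jN_j^{2m-2}+N\big)\lesssim N_j^{-35+18.5+2}\leq N_j^{-14}.
\end{equation*}
This is (G3). The conclusions of Proposition \ref{prop:Gate} have absolute constants, so the constants obtained here do not depend on $j$. The induction therefore closes for $N\geq N_0(m)$.

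Now we solve for each generation once more, with the same data, but with $Z$ consisting of \emph{all} the other generations just constructed. By (a), the later generations vanish on $\Omega_j$, so the coefficients do not change there. By Proposition \ref{prop:Gate}(A), the moments of every generation remain the same. By (N4), the new amplitudes solve \eqref{eq:a}. We call this solution $a[\mu]$. It is supported in $|X|\leq P_J/4$ with $P_J=Cs_J$.

The number $\delta_j$ is a continuous function of $\mu$ and of the solution with $j-1$ generations. Continuity of $a[\mu]$ follows by induction on $J$.

\smallskip
\emph{Step 3: the estimates.} By Proposition \ref{prop:Gate}(C) we have $\rho_J\geq N_J^8/4$ on the set
\[
0\leq T_{J+1}-t\leq N_J^{-13}/2000,\qquad|X-\ell_J(t)|\leq\lambda_J/5.
\]
Since $s_J=100\lambda_JN_J^{2m+31}$, the quantity in (A) is
\begin{equation*}
\gtrsim N_J^{8(m-1)-13-(2m+31)}=N_J^{6m-52}\to\infty.
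\end{equation*}

The first claim in (B) follows from conservation of $\int\rho\,dX$ and $\sum_j\lambda_jN_j^{12}\lesssim N^{12}$. The second follows by summing \eqref{eq:Density}, because $T^\sharp-T_{j+1}\leq\eta/2$ for all $j\geq j_0(N,\eta)$.

By \eqref{eq:Bernstein}, the data satisfy
\[
\sum\|a_\alpha^\pm(0)\|_{\A_P}\lesssim\sum_j(\delta_j+N_j^{-1})\lesssim\delta.
\]
Let $t\leq T+2\tau_1$. The pointwise bound in (C) follows from Proposition \ref{prop:Gate}(D). Together with \eqref{eq:Bernstein}, that statement also bounds the norms of the first generation by $C(N)$. An amplitude $a$ of a later generation has not yet met any other amplitude. It is therefore a translate of
\[
a(0)\exp\Big(-i\sum_qc_q|a(0)|^{2q}\int_0^t\mu_{m-q}\,dt'\Big).
\]
The term $q=0$ contributes a unimodular constant. So the algebra property gives $\|a(t)\|_{\A_P}\leq e^{CN}\|a(0)\|_{\A_P}$, and (C) follows.
\end{proof}

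\section{Construction of the blow-up solution}
\label{section:Blowup}

\subsection{The effect of a short pulse on the background}
Let $T'\geq\frac14$, $A\geq1$, and let $N'$ be a large integer. Put $K=A\log N'$ and $S=T'+2/N'$, and suppose that $S\leq1$. For $0<\eta<1/N'$, let $\Gamma_\eta$ be the set of continuous maps $\gamma=(\gamma_1,\dots,\gamma_m):[0,S]\to[0,\infty)^m$ such that
\begin{gather*}
\int_0^S\gamma_{m-1}\,dt=K,\qquad\int_0^S\gamma_b\,dt\leq\eta\quad(1\leq b\leq m-2),\\
\gamma_b(t)\leq\eta\quad\text{for }|t-T'|\geq\eta\quad(1\leq b\leq m).
\end{gather*}
This set is non-empty, closed, and convex.

\begin{lemma}
\label{lem:Kick}
Let $u\in C([0,T'];\A)$ solve \eqref{eq:NLS}, and let $N'$ be large in terms of $u$ and $A$. If $\eta$ is small enough and $\gamma\in\Gamma_\eta$, then the solution $U_\gamma$ to \eqref{eq:U} with datum $u(0)$ exists on $[0,S]$ and satisfies $\|U_\gamma(t)\|_\A^{2m}\leq(N')^{1/4}$. As $\eta\to0$ we have, uniformly in $\gamma$,
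\begin{equation*}
\sup_{t\leq T'-\eta}\|U_\gamma-u\|_\A\to0,\qquad\sup_{t\leq T'}\big\||U_\gamma|^2-|u|^2\big\|_\A\to0.
\end{equation*}
\end{lemma}
\begin{proof}
The term $q=0$ in \eqref{eq:U} only produces the factor $\exp(-ic_0\int_0^t\gamma_m)$, which is $1+O(\eta)$ for $t\leq T'-\eta$. We remove it. The remaining coefficients are bounded in $L^1$ independently of $\eta$. Lemma \ref{lem:Stability} gives the first limit.

Let $f=u(T')$. For $|t-T'|\leq\eta$ consider
\begin{equation*}
Y(t)=f\exp\Big(-ic_1|f|^2\int_{T'-\eta}^t\gamma_{m-1}\,dt'\Big),
\end{equation*}
which solves $i\partial_tY=c_1\gamma_{m-1}|Y|^2Y$. The functions $Y(t)$ and $|Y|^2Y(t)$ range over a compact subset of $\A$ that is independent of $\eta$ and $\gamma$. On this set $e^{is\Delta}$ converges uniformly to the identity as $s\to0$. The coefficients with $q\geq2$ have integral $O(\eta)$ over the interval. Hence Lemma \ref{lem:Stability} shows that $U_\gamma-Y\to0$ in $\A$, uniformly for $|t-T'|\leq\eta$. Since $|Y|=|f|$, the second limit follows.

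It remains to bound $Y$. Given $\varepsilon>0$, write $|f|^2$ as a finite sum of functions $a\cos(\xi\cdot x+b)$ and a remainder of norm at most $\varepsilon$. We have $\|e^{is\cos(\xi\cdot x+b)}\|_\A\lesssim1+|s|$, and therefore $\|e^{is|f|^2}\|_\A\leq C(f,\varepsilon)e^{2\varepsilon|s|}$. As $K=A\log N'$, this gives $\|Y(t)\|_\A\leq(N')^{o(1)}$ for $N'\to\infty$. For large $N'$, Picard iteration now continues $U_\gamma$ from $T'+\eta$ for a time $2/N'$, during which the norm at most doubles.
\end{proof}

\subsection{The iteration step}
We say that a solution $u\in C([0,T^\sharp];\A)$ to \eqref{eq:NLS} \emph{has a $(T,N,\delta)$-pulse} if its means $\langle|u(t)|^{2b}\rangle$ form one.

\begin{proposition}
\label{prop:Step}
Suppose that $u$ has a $(T,N,\delta)$-pulse, and let $T'=T^\sharp$. There is $B=B(u,N)$ with the following property. For every $\delta'\in(0,1]$ there are $N'\geq2N$ and a solution $u'$ with a $(T',N',\delta')$-pulse such that:
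\begin{itemize}
\item[(A)] $u'(0)-u(0)$ is smooth, vanishes for $|x|\leq N'$, and has norm $\lesssim\delta$ in $\A$.
\item[(B)] For $t\leq T+2\tau(N)$ we have $\|u'(t)\|_\A\leq B$ and $\|u'(t)-u(t)\|_{L^\infty}\lesssim\delta$.
\item[(C)] $|u'(t',0)|\geq N'$ for some $t'$ with $|t'-T'|\leq\tau(N')$.
\end{itemize}
\end{proposition}

It is essential that $B$ does not depend on $\delta'$.

\begin{proof}
We choose $N'$, $\eta$, $J$ and $L$ in this order. Let $A=2(\delta')^{-2}$, and let $N'\geq2N$ be large enough for Lemma \ref{lem:Kick}. Note that $T'\leq1-4/N'$. Let $\eta\leq\tau(N')/10$ be small. By Lemma \ref{lem:Kick}, the means $\mu_b[\gamma]=\langle|U_\gamma|^{2b}\rangle$ form a $(T,N,\delta)$-pulse for every $\gamma\in\Gamma_\eta$. They are bounded by $(N')^{1/4}$ on $[0,S]$.

\smallskip
\emph{Solving the coupled system.} For $\gamma\in\Gamma_\eta$ consider the cascade $a[\mu[\gamma]]$ with $J$ generations, and define
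\begin{equation}
\label{eq:Dilution}
P=\frac1K\int_0^S\int\E|V|^{2m-2}\,dX\,dt,\qquad\tilde\gamma_b(t)=\frac1P\int\E|V|^{2b}\,dX.
\end{equation}
Then $\int\tilde\gamma_{m-1}\,dt=K$. By Proposition \ref{prop:Cascade}(A) and (B), we have $P/P_J\to\infty$ and $\tilde\gamma_1\to0$ as $J\to\infty$, uniformly in $\gamma$ and $t$. For $1\leq b\leq m-2$, H\"older's inequality gives
\[
\int_0^S\tilde\gamma_b\,dt\leq\Big(\int_0^S\tilde\gamma_1\,dt\Big)^{\frac{m-1-b}{m-2}}K^{\frac{b-1}{m-2}}\to0.
\]
For $|t-T'|\geq\eta$ and all $b$, \eqref{eq:Khintchine} and Proposition \ref{prop:Cascade}(B) give $\tilde\gamma_b\leq C(N,\eta)\tilde\gamma_1$. We may therefore fix $J$ such that $P\geq P_J$ and $\tilde\gamma\in\Gamma_\eta$ for all $\gamma\in\Gamma_\eta$.

The map $\gamma\mapsto\tilde\gamma$ is continuous by Lemma \ref{lem:Stability} and Proposition \ref{prop:Cascade}. For fixed $J$, the amplitudes and the coefficients $\mu[\gamma]$ are uniformly bounded, and the data are bounded in $C^1$. By Gr\"onwall's inequality and the equation, $\partial_Xa_\alpha^\pm$ and $\partial_ta_\alpha^\pm$ are uniformly bounded too. So the functions $\tilde\gamma$ are uniformly bounded and uniformly Lipschitz. Schauder's theorem provides a fixed point $\gamma$. With $U=U_\gamma$, this is a solution to \eqref{eq:U}--\eqref{eq:Moments}.

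\smallskip
\emph{The new pulse.} Let $u'=u_L$ be given by Proposition \ref{prop:Superposition}. Its means converge uniformly to
\[
\mu_b'=\sum_{l=0}^b\binom bl^2\mu_{b-l}\gamma_l.
\]
Consider the interval $|t-T'|\leq\tau(N')/10$. Since $\gamma\in\Gamma_\eta$, the integral of $\mu_{m-1}'$ over it is $K+O((N')^{1/4}\tau(N'))$. The integrals of $\mu'_b$ for $1\leq b\leq m-2$ are $O((N')^{1/4}\tau(N'))$. For $|t-T'|\geq\tau(N')/10$ we have $\mu'_b\lesssim(N')^{1/4}$. Since $K=2(\delta')^{-2}\log N'$ and $N'$ is large, $u'$ has a $(T',N',\delta')$-pulse for large $L$.

Claim (B) follows from $u'=U_\gamma+z_L+o(1)$, Lemma \ref{lem:Kick}, and Proposition \ref{prop:Cascade}(C). We may take $B=\sup_t\|u(t)\|_\A+C(N)+1$. The function $u'(0)-u(0)=z_L(0)$ is smooth and has norm $\lesssim\delta$.

\smallskip
\emph{Choice of $H$ and $x_L$.} There is $t'$ with $|t'-T'|\leq\eta$ and $\gamma_{m-1}(t')\geq1/(4\eta)$. We know that $\langle|y_L(t')|^{2m-2}\rangle\to\gamma_{m-1}(t')$. If $\eta$ was chosen small enough, then for large $L$ there is $x_*\in\R^2$ with $|y_L(t',x_*)|\geq3N'$. Put $x_L=x_*+2Ht'\omega$. Then $|z_L(t',0)|\geq3N'$, and (C) follows because $\|U_\gamma\|_\A\leq N'$.

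Finally, $\omega\cdot e_1\neq0$. For large $L$ we can thus choose $H\in[L^4,2L^4]$ such that $x_L\cdot e_1\in LP(\frac12+\Z)$. Then $z_L(0)$ vanishes for $|x_1|<LP/4$, which completes the proof of (A).
\end{proof}

\begin{lemma}
\label{lem:Start}
There is a solution with smooth initial datum that has a $(\frac14,N',1)$-pulse for some $N'$.
\end{lemma}
\begin{proof}
Let $T'=\frac14$ and $A=2$, let $N'$ be large, and let $\eta=\tau(N')/10$. Take $U=0$ and a single generation with drift zero and speeds $v_\alpha=4\alpha$, $1\leq\alpha\leq n$. By (N3), there is a solution to \eqref{eq:a} with
\[
a_\alpha^-=0,\qquad|a_\alpha^+|=\chi\big(X-4\alpha(t-T')\big).
\]
It is supported in $|X|\lesssim n$ and satisfies $\int\rho\,dX\lesssim n$. We have $\rho\lesssim1/\eta$ for $|t-T'|\geq\eta$, and $\rho=n$ for $|X|\leq\frac14$, $|t-T'|\leq\frac1{16n}$.

Define $P$ and $\tilde\gamma$ by \eqref{eq:Dilution}. Then $P\gtrsim n^{m-2}/K$. As in the preceding proof, $\tilde\gamma\in\Gamma_\eta$ for large $n$, and \eqref{eq:U}--\eqref{eq:Moments} hold with $\gamma=\tilde\gamma$. Proposition \ref{prop:Superposition} gives solutions whose means converge uniformly to $\tilde\gamma$, which is a $(\frac14,N',1)$-pulse.
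\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:Main}]
We construct solutions $u^\nu$ with $(T^{(\nu)},N^{(\nu)},\delta^{(\nu)})$-pulses, starting with the solution $u^0$ from Lemma \ref{lem:Start}. Given $u^\nu$, let $B_\nu$ be the constant from Proposition \ref{prop:Step}. Choose $\delta^{(\nu+1)}\leq\delta^{(\nu)}/2$ small in terms of $B_\nu$, and let $u^{\nu+1}$ be the solution which that proposition provides.

By Proposition \ref{prop:Step}(A), the data $u^\nu(0)$ converge in $\A$ to some $u_0$, and
\begin{equation*}
\|u_0-u^{\nu+1}(0)\|_\A\lesssim\delta^{(\nu+1)}.
\end{equation*}
On every bounded set the sequence $u^\nu(0)$ is eventually constant, since $N^{(\nu)}\to\infty$. Hence $u_0$ is smooth.

Let $u$ be the solution with datum $u_0$, and let $I_\nu=[0,T^{(\nu)}+2\tau(N^{(\nu)})]$. On $I_\nu$ we have $\|u^{\nu+1}(t)\|_\A\leq B_\nu$. If $\delta^{(\nu+1)}$ is small enough in terms of $B_\nu$, then Lemma \ref{lem:Stability} shows that $u$ exists on $I_\nu$, with $\|u(t)-u^{\nu+1}(t)\|_\A\leq1$. By Proposition \ref{prop:Step}(B),
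\begin{equation*}
\sup_{t\in I_\nu}\|u(t)-u^\nu(t)\|_{L^\infty}\lesssim1.
\end{equation*}
The times $T^{(\nu)}$ increase to some $T_*\leq1$, so $u\in C([0,T_*);\A)$.

For $\nu\geq1$, Proposition \ref{prop:Step}(C) gives times $t_\nu\in I_\nu\subseteq[0,T_*)$ with $t_\nu\to T_*$ and $|u^\nu(t_\nu,0)|\geq N^{(\nu)}$. Hence
\[
|u(t_\nu,0)|\geq N^{(\nu)}-C\to\infty.
\]
By uniqueness, $u$ is also the solution in $M_{\infty,1}$. Since $M_{\infty,1}\hookrightarrow L^\infty$, it cannot be continued to time $T_*$ in that space.
\end{proof}

\end{document}
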